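\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}

\title{Pseudo-Anosov flows on generic toroidal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if two 3-manifolds with incompressible torus boundary are glued by a sufficiently complicated map, then the gluing torus can be made transverse to any given pseudo-Anosov flow on the resulting manifold. In particular this manifold carries no transitive pseudo-Anosov flow. It carries an Anosov flow exactly when the two pieces satisfy a condition that does not involve the gluing map. We further show that when any collection of pieces is glued at random along any graph of tori, with probability tending to one every pseudo-Anosov flow is transverse to all the gluing tori, up to isotopy. This answers, for generic gluings, a question of Barbot and Fenley. The main tool is an analogue, for periodic orbits, of Hatcher's theorem on boundary slopes.
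\end{abstract}

\maketitle

\section{Introduction}

Anosov and pseudo-Anosov flows tie hyperbolic dynamics to the topology of 3-manifolds. A basic open problem is to decide which manifolds carry such a flow, and which carry a transitive one, i.e.\ one with a dense orbit.

Most of the known examples on toroidal manifolds come from gluing. Franks and Williams \cite{FW} glued an attractor to a repeller along a transverse torus, and obtained a non-transitive flow. Bonatti and Langevin \cite{BL} found a transitive flow that has a transverse torus and is not a suspension. B\'eguin, Bonatti and Yu \cite{BBY} developed these examples into a general construction. The flows of Handel and Thurston \cite{HT} are of a different kind, since their gluing tori contain periodic orbits. Paulet \cite{Pau} proved a general gluing theorem for such tori.

Much less is known about obstructions. Barbot \cite{Ba95} and Barbot--Fenley \cite{BF13} showed that the tori of the JSJ decomposition can be homotoped to be transverse to the flow outside finitely many periodic orbits. They also described the flow in the Seifert pieces \cite{Ba96,BF13,BF21}. At the end of \cite{BF13} they ask what the flow looks like in an atoroidal piece, and whether the boundary tori of such a piece are always isotopic to transverse tori. The examples of \cite{Pau} show that tangent orbits cannot always be removed. Yang and Yu \cite{YY} classified the non-transitive Anosov flows on gluings of two figure-eight knot exteriors, and asked about transitive ones. The recent theorems of Bowden--Colin \cite{BC}, Gabai--Li \cite{GL} and Barthelm\'e--Paulet \cite{BP} concern the number of flows on a fixed closed manifold.

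In this paper we fix the pieces and let the gluing vary. We show that for a generic gluing the answer to the transversality question of Barbot and Fenley is yes, for all flows at once.

A \textbf{piece} is a compact, connected, oriented, irreducible 3-manifold whose boundary is a non-empty union of incompressible tori. We exclude $T^2\times I$ and the twisted $I$-bundle over the Klein bottle, and make no other assumption. Fix a reference slope $\mu_T$ on each boundary torus $T$. We write $\Delta$ for the geometric intersection number of two slopes, so that slopes are adjacent in the Farey graph when $\Delta=1$. The \textbf{complexity} of an orientation reversing gluing map $f\colon T\to T'$ is the distance from $f(\mu_T)$ to $\mu_{T'}$ in the Farey graph.

\begin{theorem}[Transversality theorem]\label{thm:main}
Let $N_1$ and $N_2$ be pieces with connected boundary. There is a constant $D$ with the following property. If $f\colon\partial N_1\to\partial N_2$ has complexity at least $D$, then for every pseudo-Anosov flow on $M_f=N_1\cup_fN_2$ the gluing torus is isotopic to a torus transverse to the flow. In particular, $M_f$ carries no transitive pseudo-Anosov flow.
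\end{theorem}

This obstruction is not explained by a lack of taut foliations. If $b_1(N_1)\geq2$, then every $M_f$ has positive first Betti number, and so has a taut foliation \cite{Ga}.

Now take any finite collection of pieces, with their boundary tori grouped in pairs so that gluing gives a connected manifold. For each pair fix an initial gluing map, and a finitely supported probability measure whose support generates $\SL_2(\Z)$ as a semigroup. A \textbf{random gluing of length $n$} is obtained by composing the initial maps with independent random walks of length $n$.

\begin{theorem}[Random gluings]\label{thm:random}
With probability tending to one as $n\to\infty$, a random gluing of length $n$ has the following property: for every pseudo-Anosov flow on the glued manifold, the gluing tori are isotopic to disjoint tori transverse to the flow.
\end{theorem}

By Stokes' theorem such a manifold carries no contact Anosov flow. If one of the gluing tori separates, it carries no transitive pseudo-Anosov flow. Theorem~\ref{thm:generic} below is a deterministic version.

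Both results rest on a restriction that a piece imposes on its boundary, whatever the rest of the manifold may be. We call a slope on a torus \textbf{periodic} if some multiple of it is freely homotopic to a multiple of a closed orbit.

\begin{theorem}[Periodic slopes]\label{thm:slopes}
Let $N$ be a piece with connected boundary. There are slopes $r_1,\dots,r_k$ on $\partial N$ and a constant $C$ with the following property. Let $\phi$ be a pseudo-Anosov flow on a closed oriented manifold $M\supset N$ in which $\partial N$ is incompressible. Then either $\partial N$ is homotopic to a torus transverse to $\phi$, or it has exactly one periodic slope $s$, and $\Delta(s,r_i)\leq C$ for some $i$.
\end{theorem}

Theorem~\ref{thm:main} also reduces the existence problem for Anosov flows on $M_f$ to two separate problems, one for each piece. Attracting hyperbolic plugs are recalled in Section~\ref{sec:anosov}.

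\begin{theorem}[Existence criterion]\label{thm:existence}
Let $N_1$ and $N_2$ be pieces with connected boundary. For every $f$ of sufficiently large complexity, $M_f$ carries an Anosov flow if and only if each $N_i$ carries an attracting hyperbolic plug whose entrance foliation has no Reeb annulus.
\end{theorem}

Answering a question of Katok, B\'eguin, Bonatti and Yu \cite{BBY} built a manifold with both a transitive and a non-transitive Anosov flow. We find that a non-transitive flow need not have a transitive companion, even if singular orbits are allowed.

\begin{corollary}\label{cor:examples}
There are infinitely many closed oriented 3-manifolds that carry an Anosov flow and no transitive pseudo-Anosov flow.
\end{corollary}

The proofs combine two ideas from earlier work. The first is the graph of leaves of the orbit space, which Barthelm\'e, Mann, Paulet and Zalloum \cite{BMPZ} proved to be a quasi-tree, and whose isometries they studied. We need constants that depend neither on the flow nor on the manifold, so we prove what we use about this graph. The second is the isotropy argument behind Hatcher's finiteness theorem for boundary slopes \cite{Ha}, which also appears in \cite{FO,NZ,JS}. Morgan and Shalen \cite{MS} relate such surface theory to actions on trees. We apply the argument to an action on a hyperbolic graph, where it holds up to a bounded error.

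Our results say nothing about gluings of small complexity. When no gluing torus separates, they do not decide whether a transitive flow exists.

\section{Pseudo-Anosov flows and chains of lozenges}\label{sec:background}

\textbf{The orbit space.} Throughout, $\phi$ is a pseudo-Anosov flow on a closed oriented 3-manifold $M$. It may be a topological one, and it need not be transitive or have singular orbits. The term Anosov flow always refers to a smooth flow. A general reference for this section is \cite{BM}.

The space $\cO$ of orbits of the lift of $\phi$ to the universal cover is a plane \cite{FM}. It has a stable and an unstable foliation, both preserved by the action of $\pi_1(M)$. Their singular points form a closed discrete set. We use the following standard facts.

\begin{enumerate}
\item[(O1)] A leaf is a properly embedded line, or a properly embedded union of $p\geq3$ rays issuing from a singular point. A stable leaf and an unstable leaf meet in at most one point.
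\item[(O2)] A non-trivial element of $\pi_1(M)$ fixes at most one point of any given leaf. It has a fixed point in $\cO$ exactly when it is freely homotopic to a non-zero multiple of a closed orbit.
\end{enumerate}

The two leaves through a point $a$ cut $\cO$ into at least four \textbf{quadrants}. Each component of the complement of the stable leaf of $a$ consists of two quadrants and the unstable half-leaf between them. The same holds with the two foliations exchanged.

\medskip

\textbf{Lozenges and tori.} A \textbf{lozenge} with corners $a$ and $b$ is an open subset of $\cO$ that is foliated as a product, and whose four sides are a stable and an unstable half-leaf of $a$ and a stable and an unstable half-leaf of $b$. It lies in one quadrant of $a$, which also contains $b$. A quadrant of $a$ contains at most one lozenge with corner $a$.

\begin{definition}
A \textbf{chain} is a sequence $(a_i)_{i\in\Z}$ of distinct points of $\cO$ such that $a_i$ and $a_{i+1}$ are the corners of a lozenge $L_i$. It is a \textbf{line} if $L_{i-1}$ and $L_i$ share a stable side for all $i$, or share an unstable side for all $i$. An incompressible torus $T\subset M$ is \textbf{scalloped} if $\pi_1(T)$ preserves a line.
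\end{definition}

We collect the results on tori that we need in one statement. They are proved in \cite{Ba95} for Anosov flows and in \cite{BF13} in general. See also \cite[Chapters 5 and 6]{BM} and the summary in \cite[Section 2]{BP}.

\begin{theorem}[Barbot, Barbot--Fenley]\label{thm:BF}
Suppose that $\phi$ is not orbit equivalent to the suspension of an Anosov diffeomorphism.
\begin{enumerate}
\item Every subgroup $P\cong\Z^2$ of $\pi_1(M)$ preserves a chain, and acts on its index set by a non-trivial group of translations.
\item A scalloped torus is homotopic to an immersed torus transverse to $\phi$. A lift of this torus projects homeomorphically onto an open subset of $\cO$ in which every stable leaf meets every unstable leaf.
\item Let $T_1,\dots,T_k$ be distinct scalloped tori of the JSJ decomposition of $M$, none of which bounds a twisted $I$-bundle over the Klein bottle. Then the transverse tori in (2) can be chosen embedded, disjoint, and isotopic to the $T_j$.
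\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:JSJ}
The hypothesis on $\phi$ holds in all our applications. Indeed, in the mapping torus of an Anosov diffeomorphism every embedded incompressible torus is isotopic to the fiber, and cutting along fibers yields only copies of $T^2\times I$.

Part (3) applies to the gluing tori as soon as all the gluing maps have large complexity. The JSJ component of a piece that contains a given boundary torus is either hyperbolic or has a unique Seifert fibration, and a map of large complexity does not match two fiber slopes.
\end{remark}

\section{Translation lengths in the graph of leaves}\label{sec:graph}

In this section we attach to every incompressible torus a vector in its first homology. We show that this vector has a definite size unless the torus is scalloped.

\begin{definition}
The \textbf{graph of leaves} $\Gamma$ has a vertex for each stable leaf and each unstable leaf of $\cO$, a singular leaf counting as one vertex. A stable leaf and an unstable leaf are joined by an edge of length one if they intersect. We denote the path metric by $d$.
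\end{definition}

The graph is connected because $\cO$ is connected, and $\pi_1(M)$ acts on it by isometries. The union of the leaves along a path in $\Gamma$ is a connected subset of $\cO$. Hence, if a leaf $H$ separates the two ends of the path, some vertex of the path meets $H$, and so is at distance at most one from $H$.

The next lemma is a form of the quasi-tree theorem of \cite{BMPZ}.

\begin{lemma}[Uniform hyperbolicity]\label{lem:hyp}
There is a universal constant $\delta$ such that, for any four vertices $x_1,\dots,x_4$ of $\Gamma$, the two largest of the numbers
\[
d(x_1,x_2)+d(x_3,x_4),\qquad d(x_1,x_3)+d(x_2,x_4),\qquad d(x_1,x_4)+d(x_2,x_3)
\]
differ by at most $\delta$.
\end{lemma}

\begin{proof}
Let $F_0,\dots,F_n$ be a geodesic in $\Gamma$. We show that every path from $F_0$ to $F_n$ passes within distance $2$ of every $F_i$. Geodesic triangles are then $3$-slim, which gives the four point condition with a universal constant \cite[Chapter III.H.1]{BH}.

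We may assume that $3\leq i\leq n-3$ and that $F_i$ is stable. It suffices to find an unstable leaf $H$ that meets $F_i$ and separates $F_0$ from $F_n$.

Let $c\colon[0,1]\to F_i$ be the arc from $F_i\cap F_{i-1}$ to $F_i\cap F_{i+1}$, and let $H_t$ be the unstable leaf through $c(t)$. By (O1), $H_{t'}$ separates $H_t$ from $H_{t''}$ whenever $t<t'<t''$. Therefore
\[
I_-=\{t: H_t\cap F_{i-2}\neq\emptyset\}\quad\text{and}\quad I_+=\{t:H_t\cap F_{i+2}\neq\emptyset\}
\]
are intervals, containing $0$ and $1$ respectively. They are disjoint because $d(F_{i-2},F_{i+2})=4$. Put $\tau=\sup I_-$. If $\tau\in I_+$, then $\tau=\inf I_+$ and $\tau\notin I_-$. So, after reversing the geodesic if necessary, we may assume that $\tau\notin I_+$. In particular $\tau<1$.

Let $H=H_\tau$, and let $W$ be the component of $\cO\setminus H$ that contains $c((\tau,1])$. Since $H$ is adjacent to $F_i$, it is disjoint from $F_j$ when $|j-i|\geq3$. It is also disjoint from $F_{i+1}=H_1$ and from $F_{i+2}$. Hence the connected set $F_{i+1}\cup\dots\cup F_n$ lies in $W$.

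We claim that $F_{i-2}$ misses $W$. This leaf contains a point of $H_0$, which is outside $W$. If it met $W$, it would contain an arc that starts on the frontier of $W$ and enters $W$. The frontier is a line in $H$ through $c(\tau)$. By holonomy along a compact segment of that line, the arc would meet $H_t$ for some $t>\tau$. This contradicts the definition of $\tau$.

The connected set $F_0\cup\dots\cup F_{i-3}$ misses $H$ and contains a point of $F_{i-2}$. It therefore lies in a component of $\cO\setminus H$ other than $W$. Thus $H$ separates $F_0$ from $F_n$.
\end{proof}

For an oriented torus $T$ we identify $\pi_1(T)$ with the lattice in $H_1(T;\R)$, and we write $v\cdot p$ for the intersection pairing.

\begin{proposition}[Translation vectors]\label{prop:vector}
Suppose that $\phi$ is not a suspension. Let $T\subset M$ be an incompressible torus and let $P=\pi_1(T)\subset\pi_1(M)$. There are a vertex $x\in\Gamma$, a primitive element $s\in P$ with a fixed point in $\cO$, and a number $\ell\geq0$, such that $v=\ell s$ satisfies
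\begin{equation}\label{eq:vector}
|v\cdot p|\leq d(x,px)\leq|v\cdot p|+4\qquad\text{for all }p\in P.
\end{equation}
If $T$ is not scalloped, then $\ell\geq\frac12$ and $s$ is the only periodic slope on $T$.
\end{proposition}

\begin{proof}
Let $(a_i)$ be a chain given by Theorem~\ref{thm:BF}(1). There is a basis $s,t$ of $P$ such that $sa_i=a_i$ and $ta_i=a_{i+m}$ for all $i$, where $m\geq1$.

If $i\neq j$, then a leaf through $a_i$ and a leaf through $a_j$ are disjoint. Indeed, they are distinct by (O2). If they crossed, $s$ would fix their unique common point, and by (O2) this point would equal both $a_i$ and $a_j$.

The points $a_{i-1}$ and $a_{i+1}$ lie in different quadrants of $a_i$. The stable leaf of $a_i$ separates them unless $L_{i-1}$ and $L_i$ share an unstable side. The unstable leaf separates them unless these lozenges share a stable side. As there are at least four quadrants, the two exceptions cannot both occur. We may thus choose, for every $i$, a leaf $Z_i$ through $a_i$ that separates $a_{i-1}$ from $a_{i+1}$.

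Let $W_i$ be the component of $\cO\setminus Z_i$ that contains $Z_{i+1}$. The connected set $W_{i+1}\cup Z_{i+1}$ misses $Z_i$, so it lies in $W_i$. The same nesting holds in the opposite direction. Therefore, for $i<j<k$, the leaf $Z_j$ separates both leaves through $a_i$ from both leaves through $a_k$.

Let $x$ be the stable leaf of $a_0$ and put $u(n)=d(x,t^nx)$. Let $n,n'\geq1$. A geodesic from $x$ to $t^{n+n'}x$ has a vertex that meets $Z_{mn}$. This vertex is within distance $2$ of $t^nx$, which is the stable leaf of $a_{mn}$. Hence
\[
u(n)+u(n')-4\leq u(n+n')\leq u(n)+u(n').
\]
So $u$ is subadditive and $u-4$ is superadditive. By Fekete's lemma the limit $\ell=\lim u(n)/n$ exists, and $\ell n\leq u(n)\leq\ell n+4$. If $p=t^ns^k$, then $d(x,px)=u(|n|)$ because $s$ fixes $x$, and $|s\cdot p|=|n|$. This proves \eqref{eq:vector}.

Now suppose that $T$ is not scalloped, so that the chain is not a line. Then $Z_i$ can be chosen stable for some index, and can be chosen unstable for some index. These possibilities are $m$-periodic in $i$. We can therefore choose the $Z_i$ so that any $2m$ consecutive ones include a stable leaf and an unstable leaf. This choice does not affect $x$ or $\ell$.

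No leaf meets both a stable $Z_i$ and an unstable $Z_j$, since it would be equal to one of them, and they are disjoint. Moreover, by the separation property, the indices $i$ for which a given leaf meets $Z_i$ are consecutive. So each leaf meets fewer than $2m$ of the $Z_i$. On the other hand, each of $Z_0,\dots,Z_{mn}$ meets one of the $u(n)+1$ vertices of a geodesic from $x$ to $t^nx$. Thus
\[
mn+1\leq 2m\,(u(n)+1),
\]
and $\ell\geq\frac12$. Finally, if $p\notin\langle s\rangle$, then \eqref{eq:vector} shows that $p$ has unbounded orbits in $\Gamma$. It has no fixed point in $\cO$, so by (O2) the slope $s$ is the only periodic one.
\end{proof}

\begin{definition}
We call $v$ the \textbf{translation vector} of $T$.
\end{definition}

By \eqref{eq:vector}, $|v\cdot p|$ is the stable translation length of $p$ on $\Gamma$. So $v\in H_1(T;\R)$ is determined by $\phi$ and $T$ up to sign. In particular it does not depend on the conjugate of $\pi_1(T)$ that is used.

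\section{Isotropic subspaces and periodic slopes}\label{sec:isotropic}

In this section we show that the translation vectors on the boundary of a piece nearly satisfy one of finitely many systems of linear equations. The systems and the size of the error depend only on the piece.

Let $N$ be a finite disjoint union of pieces. The intersection form makes
\[
H_1(\partial N;\R)=\bigoplus_{T\subset\partial N}H_1(T;\R)
\]
a symplectic vector space. We fix a Euclidean norm on it.

\begin{proposition}[Coarse isotropy]\label{prop:isotropy}
There are finitely many rational isotropic subspaces $\Lambda_1,\dots,\Lambda_q$ of $H_1(\partial N;\R)$ and a constant $C_0$, depending only on $N$, with the following property. Suppose that the fundamental group of each component of $N$ acts by isometries on a metric space that satisfies the conclusion of Lemma~\ref{lem:hyp}. Suppose that for each boundary torus $T$ there are a point $x_T$ and a vector $v_T\in H_1(T;\R)$ satisfying \eqref{eq:vector} for all $p\in\pi_1(T)$. Then $v=(v_T)$ lies within distance $C_0$ of some $\Lambda_i$.
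\end{proposition}

\begin{proof}
Fix a triangulation of $N$ with exactly one vertex on each boundary torus \cite[Section 3.1]{JS}. As usual, the simplices need not be embedded. Let $E$ be the set of edges. A boundary torus has two triangles and three edges. We orient these edges as the boundary of one of the triangles, and call them $e_1,e_2,e_3$ in cyclic order. Then
\[
e_1+e_2+e_3=0,\qquad e_1\cdot e_2=e_2\cdot e_3=e_3\cdot e_1=1.
\]
The edges occur in the same cyclic order around the other triangle.

Label the vertices of each tetrahedron $1,2,3,4$, compatibly with the orientation of $N$. For $w\in\R^E$ and a given tetrahedron, let $w_{ij}$ be the value of $w$ on its edge $ij$, and put
\[
A=w_{12}+w_{34},\qquad B=w_{13}+w_{24},\qquad C=w_{14}+w_{23}.
\]
A \textbf{type} $\sigma$ consists of the following choices: two of $A,B,C$ in each tetrahedron, and signs $\varepsilon_1,\varepsilon_2,\varepsilon_3$, not all equal, on each boundary torus. Let $K_\sigma\subset\R^E\times H_1(\partial N;\R)$ be the space of pairs $(w,v)$ such that
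\begin{enumerate}
\item[(a)] in each tetrahedron the two chosen sums are equal;
\item[(b)] on each boundary torus $T$ we have $w(e_i)=\varepsilon_i\,(v_T\cdot e_i)$ for $i=1,2,3$.
\end{enumerate}
Let $\Lambda_\sigma$ be the projection of $K_\sigma$ to $H_1(\partial N;\R)$. It is a rational subspace, and there are finitely many types.

We first check that $\Lambda_\sigma$ is isotropic. To an oriented triangle $ijk$ associate the constant 2-form
\[
\omega_{ijk}=dw_{ij}\wedge dw_{jk}+dw_{jk}\wedge dw_{ki}+dw_{ki}\wedge dw_{ij}
\]
on $\R^E$. It changes sign with the orientation of the triangle. Expanding both sides shows that in a tetrahedron
\[
\omega_{234}-\omega_{134}+\omega_{124}-\omega_{123}=dA\wedge dB+dB\wedge dC+dC\wedge dA.
\]
The right hand side vanishes on any subspace on which two of $A,B,C$ agree. Sum this identity over all tetrahedra. The interior faces cancel in pairs, so the sum of the forms of the boundary triangles vanishes on $K_\sigma$.

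We evaluate that sum on two elements $(w,v)$ and $(w',v')$ of $K_\sigma$. For consecutive edges of a boundary torus $T$,
\[
(v_T\cdot e_i)(v'_T\cdot e_{i+1})-(v_T\cdot e_{i+1})(v'_T\cdot e_i)=v_T\cdot v'_T.
\]
By (b), the two triangles of $T$ therefore contribute
\[
2(\varepsilon_1\varepsilon_2+\varepsilon_2\varepsilon_3+\varepsilon_3\varepsilon_1)\,v_T\cdot v'_T=-2\,v_T\cdot v'_T,
\]
where we used that the signs are not all equal. Thus $\sum_Tv_T\cdot v'_T=0$, and $\Lambda_\sigma$ is isotropic.

Now consider actions as in the statement. For each component of $N$, map the vertices of its universal cover equivariantly to the metric space. Since the deck group acts freely, we may prescribe the image of one lift of each vertex. For the vertex on $T$ we take a lift in the boundary plane stabilized by $\pi_1(T)$, and send it to $x_T$. Interior vertices are sent anywhere. For $e\in E$, let $w(e)$ be the distance between the images of the endpoints of a lift of $e$.

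In each tetrahedron choose the two largest of $A,B,C$. On each boundary torus choose signs with $\varepsilon_i(v_T\cdot e_i)=|v_T\cdot e_i|$. The three numbers $v_T\cdot e_i$ sum to zero, so these signs can be taken not all equal. For the resulting type $\sigma$, the pair $(w,v)$ satisfies each equation (a) up to an error $\delta$, and each equation (b) up to an error $4$.

The distance from a point to the kernel of a fixed linear map is at most a constant times the norm of its image. Hence $(w,v)$ is within a bounded distance of $K_\sigma$, and $v$ is within a bounded distance of $\Lambda_\sigma$. The bound depends only on the triangulation and the norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
Here $H_1(\partial N;\R)$ is a plane, so each $\Lambda_i$ is contained in the line spanned by a primitive class $r_i$. If $\partial N$ is scalloped, it is homotopic to a transverse torus by Theorem~\ref{thm:BF}(2).

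Suppose that it is not scalloped. By Proposition~\ref{prop:vector} it has a unique periodic slope $s$, and its translation vector is $\ell s$ with $\ell\geq\frac12$. Apply Proposition~\ref{prop:isotropy} to the action of $\pi_1(N)$ on the vertices of $\Gamma$. For some $i$, the vector $\ell s$ is within distance $C_0$ of $\R r_i$. Thus $\ell\,|s\cdot r_i|\leq C_1$, for a constant $C_1$ that depends only on $N$. Hence $\Delta(s,r_i)\leq2C_1$.
\end{proof}

\begin{remark}
Unlike the boundary slopes of essential surfaces, the periodic slopes of a piece can form an infinite set. Let $S$ be a one-holed torus with geodesic boundary, contained in a closed hyperbolic surface whose Euler characteristic is divisible by $k$. A $k$-fold fiberwise cover of the geodesic flow contains the piece $S\times S^1$, with periodic slope $k[\partial S]\pm[S^1]$. All these slopes meet $[\partial S]$ once.
\end{remark}

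\section{Transverse tori in generic gluings}\label{sec:generic}

We now compare the restrictions coming from the two sides of each gluing torus.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the gluing torus is not scalloped for some pseudo-Anosov flow on $M_f$, and let $s$ be its periodic slope, seen on $\partial N_1$. The proof of Theorem~\ref{thm:slopes} applies to both pieces. It gives $\Delta(s,r)\leq C$ and $\Delta(f(s),r')\leq C$, where $r$ and $r'$ belong to fixed finite sets of slopes on $\partial N_1$ and $\partial N_2$.

The Farey distance between two slopes is at most their intersection number. So $s$ is within a bounded Farey distance of $\mu_{\partial N_1}$, and $f(s)$ is within a bounded Farey distance of $\mu_{\partial N_2}$. Since $f$ induces an isometry of Farey graphs, its complexity is bounded in terms of $N_1$ and $N_2$.

For larger complexity the torus is therefore scalloped for every flow. By Theorem~\ref{thm:BF}(3) and Remark~\ref{rem:JSJ}, after increasing the bound, it is isotopic to a transverse torus. This torus separates $M_f$, so an orbit that crosses it never returns to it. Hence no orbit is dense.
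\end{proof}

Now let $N$ be a finite disjoint union of pieces, with boundary tori $T_1^\pm,\dots,T_k^\pm$. A \textbf{gluing} is a tuple $f=(f_j)$ of orientation reversing maps $f_j\colon T_j^+\to T_j^-$, and $M_f$ is the glued manifold. Write $\mu_j^\pm$ for the reference slopes, and $c(f)$ for the least complexity of the $f_j$. Let
\[
\mathcal P=\prod_{T\subset\partial N}\mathbb P\big(H_1(T;\R)\big),
\]
which is a product of $2k$ circles.

\begin{definition}
The \textbf{direction} of a gluing $f$ is the point $\xi(f)\in\mathcal P$ whose coordinate on $T_j^-$ is $f_j(\mu_j^+)$ and whose coordinate on $T_j^+$ is $f_j^{-1}(\mu_j^-)$.
\end{definition}

Theorem~\ref{thm:random} will follow from the next statement, which describes the gluings that we have to avoid.

\begin{theorem}\label{thm:generic}
There is a closed set $\mathcal Z\subset\mathcal P$, which is a finite union of zero sets of non-zero multilinear forms, with the following property. For every open set $U\supset\mathcal Z$ there is a constant $D$ such that, if $c(f)\geq D$ and $\xi(f)\notin U$, then for every pseudo-Anosov flow on $M_f$ the gluing tori are scalloped and are isotopic to disjoint transverse tori.
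\end{theorem}

\begin{proof}
Enlarge each subspace $\Lambda_i$ of Proposition~\ref{prop:isotropy} to a Lagrangian subspace. A point $\xi=(\xi_T)\in\mathcal P$ also defines a Lagrangian subspace $\bigoplus_T\xi_T$. Let $\mathcal Z$ be the set of $\xi$ for which this subspace meets some $\Lambda_i$ non-trivially.

For each $i$ this condition is the vanishing of a determinant, which is linear in a vector spanning each $\xi_T$. The determinant is not identically zero, because every Lagrangian subspace of a direct sum of symplectic planes is transverse to one of the coordinate Lagrangian subspaces \cite[\S41]{Ar}.

Fix $U$. Suppose that there are gluings $f^n$ with $c(f^n)\to\infty$ and $\xi(f^n)\notin U$, and flows on $M_{f^n}$ for which some gluing torus is not scalloped. Passing to a subsequence, we may assume that it is always the torus with index $1$, and that $\xi(f^n)\to\xi\notin\mathcal Z$.

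Let $v^n=(v_j^{n,\pm})\in H_1(\partial N;\R)$ consist of the translation vectors of the gluing tori. The tori $T_j^+$ and $T_j^-$ are identified in $M_{f^n}$, so we can choose the signs to have
\begin{equation}\label{eq:match}
v_j^{n,-}=f_j^n(v_j^{n,+})\qquad\text{for all }j.
\end{equation}

We claim that $|v^n|\to\infty$. By Proposition~\ref{prop:vector}, $v_1^{n,+}=\ell_ns_n$ with $s_n$ primitive and $\ell_n\geq\frac12$. If $|v^n|$ were bounded along a subsequence, then $s_n$ and $f_1^n(s_n)$ would range over finite sets. The complexity of $f_1^n$ would then be bounded along that subsequence, which proves the claim.

Pass to a further subsequence on which $v^n/|v^n|$ converges to a unit vector $v$, and $v^n$ stays within distance $C_0$ of a single $\Lambda_i$. Then $v\in\Lambda_i$.

Regard the reference slopes as primitive vectors, and put $b_n=f_j^n(\mu_j^+)$. Since $c(f^n)\to\infty$, we have $|b_n|\to\infty$. By \eqref{eq:match},
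\[
\frac{|v_j^{n,-}\cdot b_n|}{|v^n|\,|b_n|}=\frac{|v_j^{n,+}\cdot\mu_j^+|}{|v^n|\,|b_n|}\longrightarrow0.
\]
The lines $\R b_n$ converge to the coordinate of $\xi$ on $T_j^-$. So the component of $v$ on $T_j^-$ lies in that line. The same argument with $(f_j^n)^{-1}$ applies on $T_j^+$. Thus $v$ is a non-zero vector of $\Lambda_i\cap\bigoplus_T\xi_T$, contradicting $\xi\notin\mathcal Z$.

Hence all the gluing tori are scalloped when $c(f)$ is large and $\xi(f)\notin U$. We conclude by Theorem~\ref{thm:BF}(3) and Remark~\ref{rem:JSJ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $g_1,g_2,\dots$ be the increments of one of the random walks. We use the following theorem of Furstenberg \cite[Part A, Chapter II]{BoL}. Almost surely $\|g_1\cdots g_n\|\to\infty$, and the major axis of the image of the unit circle under $g_1\cdots g_n$ converges to a random line, whose law has no atoms.

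Let $\mu$ be a non-zero integer vector. The vector $g_1\cdots g_n\mu$ has length at least one, and its component along the minor axis tends to zero. So its direction converges to the same line. That line is almost surely irrational, and a sequence of slopes converging to an irrational line leaves every bounded subset of the Farey graph. Thus the random gluing $f^n$ satisfies $c(f^n)\to\infty$ almost surely.

Up to a fixed linear map, the two coordinates of $\xi(f^n)$ on a given pair of tori are the directions of $g_1\cdots g_n\mu$ and $g_n^{-1}\cdots g_1^{-1}\mu'$, for fixed integer vectors $\mu,\mu'$. Put $h=\lfloor n/2\rfloor$. The first direction differs from that of $g_1\cdots g_h\mu$ by an amount that tends to zero in probability. Applying the same fact to the walk with inverted increments, the second differs from that of $g_n^{-1}\cdots g_{h+1}^{-1}\mu'$ by an amount that tends to zero in probability. These two truncated products are independent. Therefore $\xi(f^n)$ converges in law to a product $\rho$ of $2k$ measures without atoms.

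By Fubini's theorem and induction on the number of factors, the zero set of a non-zero multilinear form is $\rho$-null. So $\rho(\mathcal Z)=0$. Given $\eta>0$, choose an open set $U\supset\mathcal Z$ with $\rho(\overline U)<\eta$, and let $D$ be given by Theorem~\ref{thm:generic}. For large $n$, with probability at least $1-2\eta$, we have both $\xi(f^n)\notin U$ and $c(f^n)\geq D$. Theorem~\ref{thm:generic} then applies to $f^n$.
\end{proof}

\section{Attracting plugs and manifolds without transitive flows}\label{sec:anosov}

Following \cite{BBY}, an \textbf{attracting hyperbolic plug} is a compact 3-manifold with a non-singular vector field that points inward along the boundary, and whose maximal invariant set is hyperbolic with one-dimensional strong stable and strong unstable bundles. By structural stability we may take the vector field to be smooth. The weak stable manifolds then cut out a $C^1$ foliation of the boundary, called the \textbf{entrance foliation}. It is a \textbf{Morse--Smale foliation}: it has finitely many closed leaves, each of which has contracting holonomy for one of its orientations, and every half-leaf of a non-closed leaf spirals onto one of them.

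\begin{theorem}[B\'eguin--Bonatti--Yu {\cite[Proposition 1.1 and Theorem 1.10]{BBY}}]\label{thm:BBY}
\leavevmode
\begin{enumerate}
\item Take two attracting hyperbolic plugs, reverse the vector field on one of them, and glue their boundaries by a diffeomorphism that makes the two entrance foliations transverse. The resulting flow is Anosov.
\item Every Morse--Smale foliation of the torus is topologically equivalent to the entrance foliation of an orientable attracting hyperbolic plug.
\end{enumerate}
\end{theorem}

To use part (1) in a prescribed isotopy class of gluings, we need a standard averaging argument.

\begin{lemma}[Straightening]\label{lem:straight}
Let $\mathcal F$ be a $C^1$ foliation of $\R^2/\Z^2$ that has a closed leaf of slope $a$ and no Reeb annulus. Then $\mathcal F$ is isotopic to foliations whose tangent lines are arbitrarily close to the constant direction $a$.
\end{lemma}

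\begin{proof}
Such a foliation is the suspension of a circle diffeomorphism with a fixed point. After an isotopy and a linear change of coordinates $(x,y)$, we may assume that $a$ is horizontal and that $\mathcal F$ is transverse to the vertical circles. Let $\Phi_t$ be the flow along the lifted leaves in $\R^2$ that increases $x$ at unit speed. Every orbit is trapped between two consecutive lifts of a closed leaf, so $|y\circ\Phi_t-y|\leq R$ for some constant $R$ and all $t$. Put
\[
Y=\frac1\tau\int_0^\tau y\circ\Phi_t\,dt.
\]
Then $\partial Y/\partial y>0$ and $Y-y$ is $\Z^2$-periodic. Hence $(x,Y)$ defines a $C^1$ diffeomorphism of the torus that is isotopic to the identity. Along the leaves,
\[
\left|\frac{dY}{dx}\right|=\frac{|y\circ\Phi_\tau-y|}{\tau}\leq\frac R\tau.
\]
Take $\tau$ large, and approximate this diffeomorphism by a smooth one in the $C^1$ topology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
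Suppose that both pieces carry plugs as in the statement. Fix one on each, and let $a_i$ be the slope of the closed leaves on $\partial N_i$. If $f$ has large complexity, then $f(a_1)\neq a_2$. By Lemma~\ref{lem:straight} we can isotope $f$ so that the two entrance foliations become transverse. Then $M_f$ carries an Anosov flow by Theorem~\ref{thm:BBY}(1).

Conversely, suppose that $f$ has large complexity and that $M_f$ carries an Anosov flow. By the proof of Theorem~\ref{thm:main} the gluing torus is scalloped, and we may isotope it to the transverse torus $T$ of Theorem~\ref{thm:BF}. The flow makes one piece an attracting hyperbolic plug, and the reversed flow does the same for the other piece. The entrance foliations are the traces on $T$ of the two weak foliations.

By Theorem~\ref{thm:BF}(2), in the universal cover of $T$ every leaf of one trace meets every leaf of the other. So each lifted trace has a transversal that meets all its leaves, and its leaf space is a line. A Reeb annulus would make that leaf space non-Hausdorff. Hence there is none.
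\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Suspend an orientation preserving circle diffeomorphism with one attracting and one repelling fixed point. This gives a Morse--Smale foliation of the torus without Reeb annuli. By Theorem~\ref{thm:BBY}(2) it is equivalent to the entrance foliation of an orientable attracting hyperbolic plug $N$. As in the previous proof, $M_f=N\cup_fN$ carries a non-transitive Anosov flow whenever $f$ has large complexity.

We check that $N$ is a piece. A manifold with an Anosov flow is irreducible, and a transverse torus in it is incompressible \cite{Br}. So $N$ is irreducible with incompressible boundary. If $N$ were the twisted $I$-bundle over the Klein bottle, then $M_f$ would be doubly covered by a torus bundle, on which every Anosov flow is a suspension \cite{Pl}. The flow on $M_f$ would then be transitive, which it is not.

By Theorem~\ref{thm:main}, $M_f$ carries no transitive pseudo-Anosov flow when the complexity of $f$ is large. It remains to see that we obtain infinitely many manifolds. Let $\lambda$ be the slope on $\partial N$ that is rationally null-homologous in $N$. When $f(\lambda)\neq\lambda$, the Mayer--Vietoris sequence shows that the torsion subgroup of $H_1(M_f;\Z)$ has order at least $\Delta(f(\lambda),\lambda)$. This number tends to infinity with the complexity of $f$.
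\end{proof}

\end{document}
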